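\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hit}{\operatorname{Hit}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Wt}{\operatorname{Wt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
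\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fL}{{\mathfrak L}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ov}{\overline}

\title[Schwartz half-densities and Prym varieties]{Schwartz half-densities on the moduli stack of $G$-bundles and characters of Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
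Let $C$ be a curve of genus $\ge 2$ over a $p$-adic field, and let $G$ be any split simple adjoint group. We describe the generic part of the Hecke spectrum on the Schwartz space of half-densities on $\Bun_G$. A small ball of smooth cameral covers, taken at a large scale, determines a Hecke-invariant direct summand. This summand has a basis indexed by characters of Prym varieties subject to a Bohr--Sommerfeld condition, and the eigenvalues are given by exact sums over weights of the dual group. Asymptotically almost all locally constant half-densities on a ball of regularly stable bundles lie in the sum of these summands.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a finite extension of $\Q_p$, $C$ is a smooth projective geometrically connected curve of genus $g\ge 2$ over $k$, and $G$ is a split simple group of adjoint type.

Let $\cS=\cS(\Bun_G,|\omega|^{1/2})$ be the Schwartz space of half-densities introduced in \cite{GK}. It carries commuting Hecke operators $T_{\la,x}$, where $\la$ is a dominant coweight and $x$ is a closed point of $C$. We write $\cH$ for the algebra they generate. The analytic Langlands program predicts that the Hecke eigenfunctions lie in $\cS$, and asks for a description of the spectrum in terms of the dual group (see \cite{EFK1, BK}). Over $\mathbb C$ the expected answer is given by real opers. Over $k$ we are not aware of even a conjectural answer.

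The known results in genus $\ge2$ concern bundles of rank $2$. The functions on the coarse moduli space defined by elements of $\cS$ are studied in \cite{BKP, KP1}, and Polishchuk \cite{P} proved that the Hecke operators for $\operatorname{PGL}_2$ are compact on $L^2$. Explicit eigenvalues are known on $\mathbb P^1$ with level structures (see \cite{EFK2, BK2}). For curves with good reduction, a small part of the spectrum is expected to come from cusp forms over the residue field (see \cite{BK}). The construction closest to ours is that of \cite{KP2}, where cusp forms for $\operatorname{SL}_2$ on a curve over $\mathbb F_q[\epsilon]/(\epsilon^2)$ are obtained from double covers.

Here we parametrize the generic part of the spectrum for every $G$, every $C$ and every $p$. Let $\Hit:T^*\Bun_G\to\cA$ be the Hitchin map, $N=\dim\cA$, and let $\cA^\diamond\subset\cA$ be the open set of sections transversal to the discriminant. For $a\in\cA^\diamond$ the cameral cover is smooth, and the Hitchin fiber is the (possibly disconnected) Prym variety $P_a$ of torsors under the regular centralizer $J_a$.

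Suppose that the cameral cover is unramified over $x$, and let $t$ be a local parameter at $x$. Then $J_a|_x$ is a torus whose Lie algebra contains the value $\varphi(x)$ of the Higgs field divided by $dt$. Let $\La_x$ be the lattice of its cocharacters defined over $k(x)$. Up to the Weyl group $W$, this is a sublattice of the coweight lattice $\La$. For $\mu\in\La_x$ let $\si_{x,\mu}(a)\in P_a(k)$ be the torsor glued by $\mu(t)$, and set
$$\Delta_\mu(x)=\prod_{\alpha(\mu)>0}\alpha(\varphi(x))^{\alpha(\mu)},$$
where $\alpha$ runs over roots. Let $\Wt(\la)$ be the set of weights of the irreducible representation of the dual group with highest weight $\la$, and let $d_\la=\dim\Gr^\la$.

Now fix $a_0\in\cA^\diamond(k)$. We call $(\la,x)$ {\it good} if $x$ is unramified for $a_0$ and the numbers $\lan\mu,\varphi(x)\ran$, $\mu\in\Wt(\la)$, are distinct. For each $\la$ this excludes finitely many $x$. A {\it compact family} of good pairs is a finite union of sets $\{\la\}\times(\text{a ball in }C(k'))$ consisting of good pairs with $k(x)=k'$.

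The points $\si_{x,\mu}(a_0)$ generate a subgroup $P^\natural$ of finite index in $P=P_{a_0}(k)$. For $a$ in a small ball $B\ni a_0$ the group $P_a(k)$ is canonically isomorphic to $P$. The Liouville form restricts to an invariant form $\theta_a$ on $P_a$. Fix an additive character $\psi$ of $k$, and let $\hbar$ be a large even power of a uniformizer. A {\it Bohr--Sommerfeld pair} consists of $a\in B$ and a character $\chi$ of $P^\natural$ which equals $\psi(\theta_a(\log(\cdot))/\hbar)$ on a fixed neighborhood of zero. These pairs are taken up to an equivalence which moves $a$ by $O(\hbar)$ (see Def.\ \ref{BS-def}).

\medskip

\noindent
{\bf Theorem A}. {\it Let $\Sigma$ be any sufficiently large compact family of good pairs, and let $B$ be a sufficiently small ball around $a_0$. For all small $\hbar$ there is a subspace $\cS_\hbar(B)\subset\cS$ of dimension $|\hbar|^{-N}\vol(\Hit^{-1}(B))$ with the following properties.

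\noindent
(i) It is a direct summand of $\cS$ as a module over the entire algebra $\cH$, and it has no eigenvalue in common with its complement.

\noindent
(ii) It has a basis $\Psi_{\nu,a,\chi}$, indexed by $\nu\in P/P^\natural$ and by classes of Bohr--Sommerfeld pairs, such that for all $(\la,x)\in\Sigma$,
\begin{equation}\label{main-eq}
T_{\la,x}\Psi_{\nu,a,\chi}=|\hbar|_{k(x)}^{d_\la/2}\sum_{\mu\in\La_x\cap\Wt(\la)}c_\nu(\la,x,\mu)\,\chi(\si_{x,\mu}(a))\cdot\Psi_{\nu,a,\chi}.
\end{equation}
The numbers $c_\nu(\la,x,\mu)$ are locally constant in $x$ and independent of $\hbar$, $a$ and $\chi$. For $\mu\in W\la$ they equal $|\Delta_\mu(x)|_{k(x)}^{-1/2}$ up to roots of unity.

\noindent
(iii) For a given $\nu$, the eigenvalues \eqref{main-eq} determine the class of $(a,\chi)$.}

\medskip

Since $\cH$ is commutative, it follows that each system \eqref{main-eq} is realized by a Schwartz eigenfunction of all Hecke operators. Conversely, every eigenvalue of $\cH$ on $\cS_\hbar(B)$ has this form on $\Sigma$, and its multiplicity in $\cS$ is at most $[P:P^\natural]$. If $x$ splits in the cameral cover, then $\mu\mapsto\chi(\si_{x,\mu}(a))$ is a point of the compact dual torus. Thus \eqref{main-eq} plays the role of the Satake transform at a tempered parameter. Inner forms of $G$ have the same stack of bundles, so they are covered as well.

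The next statement shows that these summands are generic.

\medskip

\noindent
{\bf Theorem B}. {\it Let $U\subset k^N$ be a coordinate ball in the moduli space of stable $G$-bundles without automorphisms, and let $\cS(U)_\hbar$ be the space of half-densities on $U$ that are constant on balls of radius $|\hbar|$. For every $\delta>0$ there are finitely many balls $B_i$ as in Theorem A such that, for small $\hbar$, a subspace of $\cS(U)_\hbar$ of dimension at least $(1-\delta)\dim\cS(U)_\hbar$ maps injectively into $\sum_i\cS_\hbar(B_i)\subset\cS$.}

\medskip

We do not compute the roots of unity in \eqref{main-eq}. We also neither describe nor count the eigenvalues lying near the discriminant, and we do not prove that elements of $\cS$ are square integrable.

Our main tool is the calculus of Fourier integral operators \cite{Hor}, which has no error terms over $k$ because stationary phase is exact there (see \cite{Hei}). We combine it with the fact that Hecke correspondences act on smooth Hitchin fibers by translations (see \cite{DP}). Over $\mathbb C$, quantization conditions for the Hitchin system are discussed in \cite{T}.

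The difficulty is that $\cS$ is a space of coinvariants of noncompact groups, and that $\cH$ involves points of unbounded degree. A local calculation therefore shows neither that our vectors are nonzero, nor that their span is stable under $\cH$. We solve the first problem in Sec.\ \ref{coef-sec}, by proving that their matrix coefficients have compact support. We solve the second in Sec.\ \ref{summand-sec}, by finding Hecke operators that annihilate the rest of $\cS$.

\section{Oscillating half-densities}

\subsection{Background on stationary phase}

Let $O\subset k$ be the ring of integers and $\varpi$ a uniformizer. We assume that $\psi$ has conductor $O$. All statements involving $\hbar=\varpi^{2n}$ are made for sufficiently large $n$. By a {\it unit} we mean an expression $\zeta c|\hbar|^r$, where the root of unity $\zeta$, the number $c>0$ and $r\in\Q$ do not depend on $\hbar$.

\begin{lemma}\label{phase-lem}
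Let $\Phi$ be an analytic function on a ball in $k^n$, depending analytically on parameters in a compact set, and let $I=\int\psi(\Phi(s)/\hbar)ds$. The following holds uniformly in the parameters.

\noindent
(i) If $\Phi$ has no critical points then $I=0$.

\noindent
(ii) If $\Phi$ has a single critical point $s_0$, and it is nondegenerate, then $I/\psi(\Phi(s_0)/\hbar)$ is a unit of absolute value $|\hbar|^{n/2}|\det\Phi''(s_0)|^{-1/2}$, locally constant in the parameters.
\end{lemma}

\begin{proof}
In case (i), on each ball of radius about $|\hbar|^{2/3}$ the integrand is a multiple of a nontrivial character. By (i) and the Morse lemma, (ii) reduces to Gauss integrals. Their Weil indices do not depend on $\hbar$, since $\hbar$ is a square.
\end{proof}

For a $k$-analytic manifold $U$ let $\cS(U)$ be the space of locally constant half-densities with compact support, with the $L^2$-product $(\cdot,\cdot)$. Let $\theta$ be the Liouville form on $T^*U$. For a product of balls $\Om=U_0\times\Xi\subset T^*k^n$ let $\cV(\Om)=\cV_\hbar(\Om)$ be the span of the plane waves $1_{U_0}(u)\psi(\lan\xi,u\ran/\hbar)$, $\xi\in\Xi$. Disjoint boxes give orthogonal spaces, so by additivity we define $\cV(\Om)$ for every compact open $\Om$. Its dimension is $|\hbar|^{-n}\vol(\Om)$. Let $\Op(\Om)$ be the orthogonal projector onto it.

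A {\it family} is a collection of subsets of $\cV_\hbar(\Om)$, one for each $\hbar$, with $\Om$ fixed. Its {\it wave front set} $\WF$ is the intersection of all $\Om$ that can be used here for small $\hbar$. Applying Lemma \ref{phase-lem}(i) to plane waves, we see that these notions do not depend on coordinates. In the same way, $\WF$ satisfies the usual estimates under pull-backs and under push-forwards along submersions, uniformly over compact sets of maps. Two families {\it agree near $z$} if $z$ is not in the wave front set of their difference.

Let $\cL\subset T^*U$ be a Lagrangian germ at $z$, and let $S$ be a function on $\cL$ with $dS=\theta|_\cL$. A phase $\Phi(u,s)$ {\it generates} $(\cL,S)$ if the equations $d_s\Phi=0$ are transversal, $d_u\Phi$ identifies their solution set with $\cL$, and $\Phi=S$ on this set. A family $f_\hbar$ is {\it elliptic on $(\cL,S)$ at $z$} if it agrees near $z$ with a unit multiple of $\int\psi(\Phi(u,s)/\hbar)ds$, where $\Phi$ is such a phase and $s$ runs over a small ball. We apply the same term to operators through their kernels (cut off to bounded frequencies), reversing the sign of $\theta$ on the source.

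\begin{lemma}\label{FIO-lem}
(i) Elliptic families on $(\cL,S)$ exist. Any two of them agree near $z$ up to a unit, which is locally constant in analytic parameters.

\noindent
(ii) A transversal composition of elliptic operators is elliptic, and the functions $S$ add up.

\noindent
(iii) An operator which is elliptic on the graph of a symplectomorphism $\tau$ is a unit multiple of a unitary isomorphism $\cV(\Om)\to\cV(\tau\Om)$, for small $\Om$.
\end{lemma}

\begin{proof}
(i) Choose a quadratic form $Q$ such that $\xi'=\xi-dQ(u)$ is a coordinate system on $\cL$. By Lemma \ref{phase-lem}(ii), the Fourier transform of $\psi(-Q/\hbar)f_\hbar$ at $\xi'/\hbar$ is locally a unit times $\psi((S-Q-\lan\xi',u\ran)/\hbar)$. This depends only on $(\cL,S)$. Inverting the Fourier transform gives existence.

\noindent
(ii) The sum of the phases generates the composition.

\noindent
(iii) Both products of the operator with its adjoint are elliptic on the diagonal with $S=0$. So is the identity, and we apply (i).
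\end{proof}

\subsection{Level structures and the Hitchin system}

Fix a closed point $x_0\in C$, an open substack $\cX\subset\Bun_G$ of finite type, and a large multiple $D$ of $x_0$. For a $G$-torsor $\cT$ over $k(x_0)$ consider the smooth variety of bundles $E\in\cX$ with an isomorphism $E|_D\simeq\cT_D$. Let $X$ be its manifold of $k$-points, and let $H$ be the unimodular group $\Aut(\cT_D)$. The Schwartz space $\cS(\cX)$ is the sum of the spaces of coinvariants $\cS(X)_H$ over the finitely many classes of $\cT$, and $\cS=\varinjlim\cS(\cX)$ (see \cite{GK, BK}). Our constructions do not mix different $\cT$, so we suppress this sum. We write $[f]\in\cS$ for the class of $f\in\cS(X)$.

We identify $\fg$ with $\fg^*$ by the Killing form $\lan\cdot,\cdot\ran$. Then a point of $T^*X$ is a Higgs field with poles bounded by $D$. The zero fiber $Z\subset T^*X$ of the moment map consists of the fields without poles. Let $\pi:Z\to T^*\Bun_G(k)$ be the projection.

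\begin{lemma}\label{class-lem}
(i) A family with $\WF\cap Z=\emptyset$ has zero class.

\noindent
(ii) Suppose that $\pi(z)\simeq\pi(z')$, where $z$ and $z'$ may refer to different $\cX$ and $D$. For each neighborhood $\Om'$ of $z'$ there is a neighborhood $\Om$ of $z$ with $[\cV(\Om)]\subset[\cV(\Om')]$.
\end{lemma}

\begin{proof}
(i) The average over a compact open subgroup $H_0$ has the same class, and its wave front set lies in $(H_0\cdot\WF)\cap Z=\emptyset$.

\noindent
(ii) The class is preserved by $H$. It is also preserved by the push-forward which lowers the level, and by its right inverse, the pull-back multiplied by a cutoff function.
\end{proof}

We use the following facts (see \cite{F1, DoG, DP}). For $a\in\cA^\diamond$ the cameral cover is a smooth geometrically connected $W$-cover of $C$. The Higgs bundles in $\cM=\Hit^{-1}(\cA^\diamond)$ have no automorphisms, so over $\cM$ the action of $H$ on $Z$ is free and the moment map is a submersion. The map $\cM\to\cA^\diamond$ is smooth and proper, and the Kostant section identifies it with the group scheme of the $P_a$. Hamiltonian vector fields identify $\Lie P_a$ with $\cA^*$.

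On a finite cover of $C$, any $a\in\cA$ lifts to a $1$-form $\varphi_\ft$ with values in the Cartan subalgebra $\ft$. We have
\begin{equation}\label{inj-eq}
\lan\mu,\varphi_\ft\ran\neq0\quad\text{ for } a\in\cA^\diamond,\ \ 0\neq\mu\in\La_\Q .
\end{equation}
Indeed, the annihilator of $\varphi_\ft$ in $\La_\Q$ is $W$-invariant because the cover is connected, and $\La_\Q$ is irreducible.

\subsection{Reduction to a substack of finite type}

Following \cite{DrG}, let $\cX_R$ be the open substack of bundles whose Harder--Narasimhan coweight lies in the convex hull of $W\cdot R\rho^\vee$. Part (i) below uses the idea of the extension lemma of \cite{BKP, KP1}.

\begin{lemma}\label{trunc-lem}
Let $\cX=\cX_R$ with $R$ large.

\noindent
(i) The map $\cS(\cX)\to\cS$ is an isomorphism.

\noindent
(ii) There is a compact open $U\subset X$ with $HU=X$.

\noindent
(iii) If $z\in Z$ and $\Hit(z)=0$, then the closure of $Hz$ meets the zero section of $T^*X$.
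\end{lemma}

\begin{proof}
Let $\eta$ be the Harder--Narasimhan coweight of $E$, and let $M$ be the Levi subgroup generated by the simple roots with $\alpha_i(\eta)\le2g-2$. A generic dominant central cocharacter of $M$ defines a grading $\fg=\oplus\fg_j$. For $j>0$ all slopes of the corresponding subquotient $\fg_{j,E}$ of $\ad E$ exceed $2g-2$. Hence $H^1(\fg_{j,E})=H^0(\fg_{-j,E})=0$. It follows that $E$ comes from an $M$-bundle $E_M$, and that $\Aut(E)$ is an extension of $\Aut(E_M)$ by a unipotent group.

\noindent
(i) Let $\cX'\supset\cX$ be of finite type, with the manifold $X'$. It suffices to show that the smooth homology of $H$ with coefficients in $\cS(X')/\cS(X)$ vanishes. Stratify $X'\setminus X$ by invariant subvarieties with geometric quotients. On a stratum, the homology is the space of compactly supported sections of a sheaf on the quotient, whose stalks are sums of homologies of orbits. By Shapiro's lemma, the orbit of $E$ contributes the homology of $\Aut(E)$ with coefficients in the character $|\det H^0(\ad E)\otimes\det H^1(\ad E)|^{-1/2}$. Here $M\neq G$, since $E\notin\cX$. The weight of our cocharacter on the product of determinants is
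$$\sum_{j>0}j\bigl(h^0(\fg_{j,E})-h^1(\fg_{-j,E})\bigr)=2(1-g)\sum_{j>0}j\dim\fg_j\neq0 .$$
Unipotent groups have no higher smooth homology, and the center of $\Aut(E_M)$ acts by a nontrivial character. So the homology vanishes.

\noindent
(ii) A bundle degenerates over $k$ to its associated graded, and $\cX$ has finitely many strata. So it is enough to cover by a compact set the semistable bundles of a fixed degree for a Levi subgroup. They form a stack $[Y/\GL_m]$, where $Y$ has a projective good quotient (see \cite{R}). Over an affine open subset of this quotient, embed $Y$ as a closed subvariety in a representation. Consider $k$-points with bounded invariants whose norm is nearly minimal in their $\GL_m(k)$-orbit. If these were unbounded, a rescaled subsequence would converge to a nonzero vector of the null cone. By \cite{Kempf} this vector is contracted to $0$ by a cocharacter over $k$, which contradicts minimality.

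\noindent
(iii) Let $\pi(z)=(E,\varphi)$. By the slope condition, $\varphi$ has no components with $j<0$. So the central cocharacter degenerates $\varphi$ to a nilpotent Higgs field on $E_M$. The Jacobson--Morozov parabolic of this field degenerates the pair further to $(E',0)$. We must check that $E'\in\cX$.

Modulo the center of $M$, our data vary in a bounded family independent of $R$. Hence the Harder--Narasimhan coweight of the $M$-bundle $E'$ is $\eta+v$, where $v$ is a combination of coroots of $M$, bounded independently of $R$. We need $(w\omega_i)(\eta+v)\le R\omega_i(\rho^\vee)$ for all $w\in W$ and all fundamental weights $\omega_i$. Set $s_i=\omega_i(R\rho^\vee-\eta)\ge0$. Applying $\alpha_i$ to $R\rho^\vee-\eta=\sum s_j\alpha_j^\vee$ gives $R\le2s_i+\alpha_i(\eta)$. If $w\omega_i\neq\omega_i$, the inequality for $\eta$ holds with a margin of at least $s_i+\alpha_i(\eta)\ge R/2$. If $w\omega_i=\omega_i$ and $\alpha_i$ is a root of $M$, the margin is $s_i\ge R/2-g+1$. In the remaining case $\omega_i(v)=0$.
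\end{proof}

\section{Compact support of matrix coefficients}\label{coef-sec}

Let $\cX=\cX_R$ be as in Lemma \ref{trunc-lem}. The following result is a global analog of the intertwining argument used to construct supercuspidal representations (see \cite{Howe}).

\begin{prop}\label{coef-prop}
Let $K\subset Z$ be a compact set with $\Hit(K)\subset\cA^\diamond$. There is a neighborhood $\Om$ of $K$ such that for small $\hbar$, for all $f\in\cV(\Om)$ and all $f'\in\cS(X)$, the function $h\mapsto(hf,f')$ has compact support in $H$. If also $f'\in\cV(\Om)$, then the support lies in a compact set independent of $\hbar$, $f$ and $f'$.
\end{prop}

It is essential that the bound on $\hbar$ does not depend on $f'$. Because of this, the formula
\begin{equation}\label{pairing-eq}
\{f,[f']\}=\int_H(hf,f')\,dh
\end{equation}
defines a pairing of $\cV(\Om)$ with all of $\cS$.

\subsection{Regluing along a circle}

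Take $U$ as in Lemma \ref{trunc-lem}(ii), containing the projection of $K$, and cut it into small coordinate balls. Let $\mathbb D$ be a small closed rigid disc around $x_0$, with boundary circle $\mathbb A$. Extend the level structure of the bundle $E_u$, $u\in U$, to an isomorphism with $\cT$ over $\mathbb D$, analytically in $u$. Denote the resulting object by $\hat u$.

Let $\mathbf G=\Aut(\cT)$. The analytic loop group $\mathbf G(\mathbb A)$ acts on such objects on the right, by regluing. The forgetful map $\pr$ to $X$ has as fibers free orbits of $\ker(\mathbf G(\mathbb D)\to H)$. Let $\fB$ be the Lie algebra of $\mathbf G(\mathbb A)$, with the sup norm in a basis with integral structure constants. Let $\fB^+$ be the Lie algebra of the above kernel, and let $\fB^-_u$ be the space of sections of $\ad E_u$ outside the open disc. Since $H^0(\ad E_u(-D))=0$, we have an exact sequence
$$0\to\fB_u^-\oplus\fB^+\to\fB\xrightarrow{\,p_u\,}T_uX\to0 .$$
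The open mapping and inverse function theorems give the following, uniformly in $u\in U$.

\smallskip
\noindent
(a) $|Y_\pm|=O(|Y_-+Y_+|)$ for $Y_-\in\fB_u^-$ and $Y_+\in\fB^+$.

\noindent
(b) For small $Y$ the point $v=\pr(\hat ue^Y)$ is analytic in $Y$ and equals $u+p_u(Y)+O(|Y|^2)$. Moreover, $\hat v=\hat ue^Ye^{Y_+}$ with $Y_+\in\fB^+$ and $|Y_+|=O(|Y|)$.

\noindent
(c) For small $Y$ one has $\hat ue^Y=\hat u$ if and only if $Y\in\fB_u^-$.

\smallskip
If $u$ and $hu$ are both in $U$, we define $\ga_u\in\mathbf G(\mathbb D)$ by $\widehat{hu}=\hat u\ga_u$, using the isomorphism $E_u\simeq E_{hu}$ given by $h$.

\begin{lemma}\label{direction-lem}
There exist $c_0>0$ and a neighborhood $\Om\subset T^*U$ of $K$ with the following property. For each $\delta>0$, all $h$ outside a compact set, and all $(u,\xi)\in\Om$ with $hu\in U$, there is $Y\in\fB$ such that
$$|Y|\le1,\qquad|\Ad(\ga_u^{-1})Y|\le\delta,\qquad|\lan\xi,p_uY\ran|\ge c_0 .$$
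\end{lemma}

\begin{proof}
Suppose not. Then there are $(u_i,\xi_i)\to(u,\varphi)\in K$, numbers $\delta_i\le1$ and elements $h_i$ violating the assertion with $c_0=1/i$, and we can take $h_i$ as large as we wish compared with $\delta_i^{-1}$. We can assume that $h_iu_i$ converges.

Let $A_i$ be the matrix of $\Ad(\ga_{u_i}^{-1})$, and let $s_j=|{\wedge^j}A_i|/|{\wedge^{j-1}}A_i|$ be its singular values for the Gauss norm. They decrease with $j$, their product is $1$, and $s_1$ tends to infinity with $h_i$. So we can arrange that for some fixed $j$ with $0<j<\dim\fg$,
$$s_{j+1}/\min(1,s_j)=o(\delta_i).$$
The matrices $\wedge^jA_i$ come from maps of vector bundles on $C$, and these bundles vary in a compact family. Hence, after rescaling to norm $1$, a subsequence converges to a nonzero map of bundles on $C$. It has generic rank one, since $s_{j+1}/s_j\to0$.

Let $\beta_i$ be the rescaled wedge product of $j$ rows of $A_i$ containing a largest minor. We can assume that $\beta_i$ converges to a nonzero decomposable $j$-form. Its kernel $V$ has codimension $j$. Since $V$ is determined by the above map of rank one, it is defined over $k(C)$, as a subspace of the generic fiber of $\ad E_u$.

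The space $V$ is spanned by limits of the contractions $v_i$ of $\beta_i$ with $j+1$ basis vectors. The entries of $A_iv_i$ are rescaled minors of size $j+1$, so $|A_iv_i|\le s_{j+1}\to0$. Therefore all invariant polynomials of positive degree vanish on $V$, i.e., $V$ consists of nilpotent elements.

Similarly, $V^\perp$ is spanned by limits of the contractions $w_i$ of $\beta_i$ with $j-1$ basis vectors. Since $A_i$ preserves the Killing form, $|A_iw_i|=O(1/s_j)$. Thus for any analytic function $b$ on $\mathbb A$ the vectors $Y_i=b[v_i,w_i]$ are bounded, and $|A_iY_i|=o(\delta_i)$. By our assumption, $\lan\xi_i,p_{u_i}Y_i\ran\to0$. In the limit we get $\Tr\Res b\lan\varphi,[v,w]\ran=0$ for all $b$. Hence $[\varphi,V]\subset V$.

By \eqref{inj-eq}, the roots take distinct nonzero values on $\varphi_\ft$. So over the algebraic closure of $k(C)$ the space $V$ is a nonzero sum of root spaces. The corresponding set of roots is $W$-invariant, so $V$ contains an element $e_\alpha+e_{-\alpha}$. This element is not nilpotent, which is a contradiction.
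\end{proof}

\subsection{The proof of Proposition \ref{coef-prop}}

Since $HU=X$, we can assume that $f'$ is supported in $U$. We can also assume that $f$ is a plane wave attached to a box in $\Om$, with frequency $\xi$. Set $r=c_1|\hbar|$, where $c_1\in|k^*|$ and $c_0c_1>1$. Choose $\eps\le r$ in $|k^*|$ such that $f'$ is constant on balls of radius $c\,\eps$, where $c$ is a large fixed constant. If $f'\in\cV(\Om)$, we can take $\eps/r$ independent of $\hbar$. We will show that $(hf,f')=0$ whenever $h$ satisfies the conclusion of Lemma \ref{direction-lem} with $\delta=\eps/r$. The implied constants below do not depend on $h$, $\eps$ or $\hbar$.

\medskip
\noindent
{\bf Step 1}. We partition the domain of integration $U\cap h^{-1}U$. For $u$ in this set define
$$\|Y\|=\max\bigl(|Y|/r,\ |\Ad(\ga_u^{-1})Y|/\eps\bigr),\qquad\Gamma_u=\exp\{\|Y\|\le1\},\qquad U_u=\pr(\hat u\Gamma_u).$$
We have $\|[Y,Y']\|\le r\|Y\|\|Y'\|$, so $\Gamma_u$ is a group. By (b), the open set $U_u$ lies within $O(r)$ of $u$, and $hU_u$ lies within $O(\eps)$ of $hu$.

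Let $v=\pr(\hat ue^Y)\in U_u$. Applying (b) at $u$ and at $hu$, we get $\hat v=\hat ue^Y\kappa$ and $\widehat{hv}=\hat ue^Y\ga_u\kappa'$, with small $\kappa,\kappa'\in\exp\fB^+$. Hence $\ga_v=\kappa^{-1}\ga_u\kappa'$. Since $\kappa$ and $\kappa'$ act on $\fB$ isometrically, $\Gamma_v=\kappa^{-1}\Gamma_u\kappa$, and so $U_v=U_u$. Thus the sets $U_u$ form a partition.

\medskip
\noindent
{\bf Step 2}. We show that $U_u$ is a polydisc. The norm $\|\cdot\|$ is discretely valued, so $\fB_u^-\oplus\fB^+$ has an orthogonal complement. Let $\fm$ be the unit ball in this complement. By (a) at $u$ and at $hu$, the estimate (a) also holds for $\|\cdot\|$. Therefore, on any ball of fixed radius for $\|\cdot\|$, the map
\begin{equation}\label{triple-eq}
Y_-+Y_0+Y_+\mapsto\log(e^{Y_-}e^{Y_0}e^{Y_+}),
\end{equation}
where $Y_0$ lies in the complement, differs from the identity by a map with Lipschitz constant $O(r)$. So it is an isometric bijection of this ball. In particular, $\iota(Y_0)=\pr(\hat ue^{Y_0})$ maps $\fm$ onto $U_u$.

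If $\iota(Y_0)=\iota(Y_0')$, then $\hat ue^{Y_0'}=\hat ue^{Y_0}e^{Y_+}$, and $\|Y_+\|=O(1)$ by (b) at $u$ and at $hu$. By (c), $e^{Y_0'}=e^{Y_-}e^{Y_0}e^{Y_+}$ with $Y_-\in\fB_u^-$ and $\|Y_-\|=O(1)$. Since \eqref{triple-eq} is injective, $Y_0=Y_0'$. Thus $\iota$ is bijective.

The same estimates hold over all finite extensions of $k$, and the differential of \eqref{triple-eq} is invertible. So $\iota$ and $h\iota$ are \'etale on the entire rigid polydisc $\fm$. Their Jacobians are then invertible power series, and hence have constant absolute values.

\medskip
\noindent
{\bf Step 3}. The half-density $f'$ is constant on $hU_u$, and $r^2=o(|\hbar|)$. By Step 2 and (b), the contribution of $U_u$ to $(hf,f')$ is a multiple of
$$\int_\fm\psi(\lan\xi,p_uY_0\ran/\hbar)\,dY_0 .$$
By orthogonality, $p_u(\fm)=p_u(\{\|Y\|\le1\})$. So by Lemma \ref{direction-lem}, the linear form in the exponent takes on $\fm$ a value of size at least $c_0r/|\hbar|>1$. Hence the integral is zero. \qed

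\section{From Hitchin fibers to Schwartz half-densities}

\subsection{Action-angle coordinates}

Let $a_i$ be homogeneous linear coordinates on $\cA$, of degrees $n_i$ as functions of the Higgs field. Let $v_i$ be the dual coordinates on $\cA^*$. Since $P_a(k)$ is compact, the logarithm extends to a homomorphism $\log:P_a(k)\to\cA^*$, and $(a,v)=(\Hit,\log)$ are local coordinates on $\cM(k)$.

Let $B$ be a small ball around $a_0$, and let $\cM_B\subset\cM(k)$ be its preimage. By properness, the sections with constant $v$ identify the groups $P_a(k)$, $a\in B$, with $P$. Thus $\cM_B=P\times B$ is an open subset of $T^*P=P\times\cA$. Set
$$\theta_a(v)=\sum n_ia_iv_i,\qquad F(a,v)=\theta_a(v)-\lan a,v\ran .$$

\begin{lemma}\label{angle-lem}
(i) On $\cM_B$ we have $\theta=\sum a_idv_i+dF$.

\noindent
(ii) The differential of $S_{x,\mu}(a)=\theta_a(\log\si_{x,\mu}(a))$ is $\log\si_{x,\mu}(a)$.

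\noindent
(iii) The subgroup $P^\natural$ is open. More precisely, there is a ball $I$ parametrizing tuples $(x_i,\mu_i)$, with $(\mu_i^+,x_i)$ good, such that $\sum_i\si_{x_i,\mu_i}(a_0)$ maps $I$ isomorphically onto a coset of a lattice $L\subset\cA^*$.
\end{lemma}

Here $\mu^+$ is the dominant conjugate of $\mu$, and $L$ is embedded in $P$ by the exponential map.

\begin{proof}
(i) The Hamiltonian field of $a_i$ is $\partial/\partial v_i$. By homogeneity, $\theta$ takes on it the value $n_ia_i$, so the Lie derivative of $\theta$ along it is $(n_i-1)da_i$. Also, $\theta$ vanishes on the Kostant section, which lies in one cotangent fiber. This gives the formula near the zero section.

Therefore multiplication by $l$ multiplies $\theta$ by $l$ on the neutral component of $\cM$. Translation by $\si_{x,\mu}$ is a Hecke modification at a fixed point which does not change the Higgs field, so it preserves $\theta$. Over $\ov k$ these translations act transitively on the components, so $[l]^*\theta=l\theta$ on all of $\cM$. Some multiple of any $k$-point is close to zero, and the formula follows.

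\noindent
(ii) This restates the vanishing of $\theta$ on the section $\si_{x,\mu}$.

\noindent
(iii) The derivative of $\si_{x,\mu}$ in $x$ is the class of $\pm\mu/t$ in $H^1(C,\Lie J_a)$. By Serre duality, a covector killing all these classes is a section of $(\Lie J_a)^*\otimes\omega_C$ vanishing at infinitely many split points. So it is zero, and some sum of the maps $x\mapsto\si_{x,\mu}(a_0)$ is a submersion at some point. It remains to restrict it to a small transversal ball.
\end{proof}

Since $P^\natural/L$ is finite and good points are dense, we can make the phrase ``sufficiently large'' in Theorem A precise. We require that $\Sigma$ contain the pairs used in (iii), and that the $\si_{x,\mu}(a_0)$ with $(\mu^+,x)\in\Sigma$ generate $P^\natural$. We take $x_0$ outside $\Sigma$. We take $B$ so small that $\si_{x,\mu}(a)\in\si_{x,\mu}(a_0)+L$ for all $(x,\mu)$ occurring in \eqref{main-eq}.

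\begin{definition}\label{BS-def}
A {\it Bohr--Sommerfeld pair} is a point $a\in B$ together with a character $\chi$ of $P^\natural$ such that $\chi|_L=\psi(\theta_a/\hbar)$. Two pairs are {\it equivalent} if they give the same character $\chi_0=\chi\cdot\psi(-F(a,\log(\cdot))/\hbar)$.
\end{definition}

Thus, classes of pairs correspond to characters $\chi_0$ of $P^\natural$ with $\chi_0|_L=\psi(\lan a,\cdot\ran/\hbar)$ for some $a\in B$. Translating such characters to the cosets $\nu\in P/P^\natural$, and extending by zero, we get an orthogonal basis $e_{\nu,a,\chi}$ of $\cV(\cM_B)\subset\cS(P)$.

Let $R_{x,\mu}$ be the operator which multiplies $e_{\nu,a,\chi}$ by
\begin{equation}\label{mult-eq}
\chi(\si_{x,\mu}(a))=\chi_0(p_0)\,\psi\bigl((S_{x,\mu}(a)-\lan a,\log p_0\ran)/\hbar\bigr),\qquad p_0=\si_{x,\mu}(a_0).
\end{equation}
By Lemma \ref{angle-lem}(ii), the differential of the phase lies in $L$, so this number depends only on the class of $(a,\chi)$. The kernel $R_{x,\mu}(p,p')$ is supported on $p'\in p+p_0+L$, where it equals
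$$|\hbar|^{-N}\int_B\psi\bigl((\lan a,\log(p-p')\ran+S_{x,\mu}(a))/\hbar\bigr)da .$$
Hence $R_{x,\mu}$ is elliptic on the graph $m'=m+\si_{x,\mu}$, where $m'$ is the source point, with $S=F(m')-F(m)$.

\subsection{The embedding into the Schwartz space}

Choose $\cX=\cX_R$ containing all bundles that occur in $\cM_B$. By Lemma \ref{angle-lem}(i), the graph of $\pi$ is a Lagrangian submanifold $\cL\subset T^*X\times T^*P$, and we can take $S=F$ on it. We quantize it by the method used in \cite{GS} for compact Lie groups.

Let $\pi(z)=m\in\cM_B$. A triple $(H_0,\Om,V)$ is {\it adapted} if $H_0\subset H$ is a compact open subgroup, $\Om\ni z$ and $V\ni m$ are compact open sets, $\Om$ is $H_0$-invariant, and $\pi:\Om\cap Z\to V$ is a principal $H_0$-bundle. Since the action is free at $z$, there are arbitrarily small adapted triples.

\begin{lemma}\label{lift-lem}
Let $Q$ be an operator which is elliptic on $(\cL,F)$ at $(z,m)$. For a small adapted triple, $\Op(\Om)Q$ is a unit multiple of a unitary isomorphism $\cV(V)\to\cV(\Om)^{H_0}$. Near $m$, the map $f\mapsto[\Op(\Om)Qf]$ does not depend, up to a unit, on $Q$, on $z$ or on the triple.
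\end{lemma}

\begin{proof}
The pair $(\cL,F)$ is $H$-invariant. By Lemma \ref{FIO-lem}(i) with the parameter $h$, the operators $hQ$ and $Q$ agree near $(z,m)$ for $h$ close to $1$. So the image consists of invariants.

By Darboux's theorem, we can locally identify $T^*X$ with $T^*k^e\times T^*P$ so that $Z=k^e\times T^*P$ and $\pi$ is the projection. By Lemma \ref{FIO-lem}, $Q$ is then the map $f\mapsto1\otimes f$ followed by a multiple of a unitary operator. So it is injective.

Both $QQ^*$ and the averaging over $H_0$ are elliptic on $Z\times_\cM Z$, with $S=0$. For the averaging we use the phase $\lan\xi,u-hu'\ran$ in the variables $(\xi,h)$, and the fact that the moment map is a submersion. Hence these two operators are proportional on $\cV(\Om)$. This proves the first assertion.

Independence of $Q$ is Lemma \ref{FIO-lem}(i), and any two choices of $z$ differ by an element of $H$. If $(H_1,\Om_1,V_1)$ is a smaller triple and $f\in\cV(V_1)$, then $\Op(\Om)Qf$ is the sum of $[H_0:H_1]$ translates of $\Op(\Om_1)Qf$. So the two classes are proportional.
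\end{proof}

Partition $\cM_B$ into sets $V_i$ belonging to small adapted triples $(H_i,\Om_i,V_i)$, and let $Q_i$ be the corresponding unitary isomorphisms. Define
$$\Theta:\cV(\cM_B)\to\cS,\qquad\Theta(f)=\sum_i\vol(H_i)^{-1/2}[Q_i\Op(V_i)f],$$
and let $\cS_\hbar(B)$ be its image.

\begin{prop}\label{embed-prop}
The map $\Theta$ is an isometry for the pairing \eqref{pairing-eq}, and in particular it is injective. For any $\cX$ and $D$, the classes of a family with $\Hit(\WF\cap Z)\subset B$ lie in $\cS_\hbar(B)$.
\end{prop}

\begin{proof}
The image of $Q_i$ has its wave front set in $K_i=\Om_i\cap Z$. By Proposition \ref{coef-prop}, $\{Q_if,[Q_jf']\}$ is an integral over a compact subset of $H$ independent of $\hbar$. By Lemma \ref{phase-lem}(i), only those $h$ contribute for which $hK_i$ meets $K_j$. This forces $i=j$ and $h\in H_i$, and then the integral is $\vol(H_i)(f,f')$. The second assertion follows from Lemma \ref{class-lem}, since $[\cV(\Om_i)]=[\cV(\Om_i)^{H_i}]$.
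\end{proof}

It follows that $\cS_\hbar(B)$ has the dimension stated in Theorem A, and that for small $\hbar$ it does not depend on $\cX$, $D$ or the partition.

\section{Hecke operators and translations}

\subsection{Propagation of wave front sets}

Let $x\neq x_0$ be a closed point with residue field $k'$. Consider pairs $(E,E')$ of points of $X$, identified away from $x$ and in relative position $\la$. Let $p$ and $p'$ be the two projections. We enlarge $\cX$ and $D$ so that all the bundles we need belong to $X$.

The completed stalks $\fL$, $\fL'$ of $\ad E$, $\ad E'$ at $x$ are self-dual for the form $\Tr_{k'/k}\Res\lan\cdot,\cdot\ran dt$. Hence the tangent spaces $\fL/(\fL\cap\fL')$ and $\fL'/(\fL\cap\fL')$ to the fibers of $p$ and $p'$ are dual, and their sum has a canonical density $\varkappa$. The Hecke operator of \cite{EFK1, BK}, in a convenient normalization, is induced by the $H$-equivariant operator
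$$T_{\la,x}f=p_*(\varkappa^{1/2}\cdot p'^*f).$$
The Schubert variety $\ov{\Gr}{}^\la$ is Gorenstein with rational singularities (see \cite{F2}). On each fiber, the integrand is locally a constant multiple of the absolute value of a generator of its dualizing sheaf. So the integral converges.

When $x$ varies in a ball in $C(k')$, the result is locally constant in $x$. Operators at distinct points commute by Fubini's theorem, so by local constancy all of them commute. We write $T^b_{\la,x}$ for the operator obtained by inserting a locally constant cutoff function $b$ on the closed correspondence.

Suppose that a Higgs field $\varphi$ is regular at $x$ for both $E$ and $E'$, and that $\ga(t)$ is the gluing function. We call $\Res\lan\varphi,\dot\ga\ga^{-1}\ran\in k'=T_x^*C$ the {\it frequency} of the modification (compare \cite{NY}). We suppress a universal sign in the identification of frequencies with covectors.

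\begin{lemma}\label{prop-lem}
Let $f$ be a family on $X$. The wave front set of $T^b_{\la,x}f$, as a function of $x$ and of a point of $X$, consists of points $(E,\varphi;x,\xi)$ for which there is a modification $(E,E')$ at $x$ in the support of $b$, with $(E',\varphi)\in\WF(f)$ and with frequency $\xi$.
\end{lemma}

\begin{proof}
Pull back to the manifold $\widetilde X$ of pairs $(E,x)$ with a trivialization of $E$ to a high order at $x$ (by which we mean an isomorphism with a fixed constant torsor). Each point $y$ of the Schubert variety gives an analytic map $m_y:\widetilde X\to X$. Our function becomes the integral of $m_y^*f$ over a compact set of $y$, with a locally constant weight. So its wave front set lies in the union of the sets $m_y^*\WF(f)$.

The covector $m_y^*(E',\varphi)$ is given by the same field $\varphi$, viewed as a Higgs field on $E$ with a pole at $x$. Since our function does not depend on the trivialization, only the fields without this pole occur. Differentiating $\ga(t-x)$ in $x$ gives the formula for $\xi$.
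\end{proof}

In particular, for fixed $\la$ and $x$ in a fixed ball, the operators $T_{\la,x}$ preserve $\cS_\hbar(B)$ for small $\hbar$. Their restrictions to it are constant in $x$ on balls of radius comparable to $|\hbar|$.

For a ball $\Xi\subset k'$, let $T_{\la,x}[\Xi]$ be the part of the function $x\mapsto T_{\la,x}$ with Fourier transform supported in $\Xi/\hbar$. This is an integral of Hecke operators at points close to $x$, and on any given vector it is a finite sum. We include such operators in $\cH$, which does not change invariant subspaces.

\begin{lemma}\label{Springer-lem}
Fix $(E',\varphi)$ such that $\varphi_\ft$ is defined over $\ov k[[t]]$ at $x$. Consider the modifications $(E,E')$ of type $\le\la$ for which $\varphi$ stays regular.

\noindent
(i) Their frequencies have the form $\lan\mu,\varphi_\ft(x)\ran$ with $\mu\in\Wt(\la)$.

\noindent
(ii) If $\mu\in W\la$ and no other element of $\Wt(\la)$ gives the same number, then at most one modification has this frequency.

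\noindent
(iii) If $\varphi(x)$ is regular semisimple, then the modifications defined over $k'$ are those given by $\mu(t)$ with $\mu\in\La_x\cap\Wt(\la)$.
\end{lemma}

\begin{proof}
Choose any Borel subalgebra containing $\ft$. Over $\ov k((t))$ we can conjugate $\varphi$ into it, with the projection $\varphi_\ft$. Since flag varieties are proper, this can be done by a trivialization of $E'$. By the Iwasawa decomposition, we can take the gluing function in the Borel subgroup, with the projection $t^\mu$. Then the frequency is $\lan\mu,\varphi_\ft(x)\ran$. By \cite[Thm.\ 3.2]{MV}, the corresponding semi-infinite orbit meets the Schubert variety only if $\mu\in\Wt(\la)$. For $\mu\in W\la$ and a suitable choice of the Borel subalgebra, the intersection is one point. This gives (i) and (ii). Part (iii) is the standard description of the affine Springer fiber (see \cite{KL}).
\end{proof}

\subsection{The contribution of one modification}

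Fix a modification $(E,E')$ and a field $\varphi$ regular for both bundles. Let $b$ be the characteristic function of a small neighborhood of $(E,E')$.

\begin{lemma}\label{extremal-lem}
Assume that the relative position is exactly $\la$, and that $\ad(\varphi/dt)$ has determinant $\Delta\neq0$ on $\fL/(\fL\cap\fL')$. Then near $(E',\varphi)$ the operator $T^b_{\la,x}$ is elliptic, with $S=0$, on the graph of an $H$-equivariant germ of a symplectomorphism $\tau$ sending $(E',\varphi)$ to $(E,\varphi)$. Moreover, $|\Delta/\hbar^{d_\la}|_{k'}^{1/2}T^b_{\la,x}$ is unitary from $\cV(\Om)$ to $\cV(\tau\Om)$.
\end{lemma}

\begin{proof}
The kernel has the phase $\lan\xi,u-p(w)\ran+\lan\xi',p'(w)-u'\ran$. Its critical set is given by $p^*\xi=p'^*\xi'$, and the critical values are zero. For given $(E',\xi')$ the equation says that $\xi'$, as a Higgs field, is regular for $E$. The derivative of this condition in $E$ is the pairing
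\begin{equation}\label{Hess-eq}
(Y',Y)\mapsto\Tr\Res\lan\varphi,[Y',Y]\ran,\qquad Y'\in\fL'/(\fL\cap\fL'),\ \ Y\in\fL/(\fL\cap\fL').
\end{equation}
It is nondegenerate by assumption. So the critical set is cut out transversally and projects locally isomorphically to the source. By symmetry the same holds for the target.

It remains to compute $(T^b)^*T^b$ on a plane wave. Its value at $E'$ is an integral over a modification $E$ of $E'$ and a further modification $E''$ of $E$. The phase is constant on the submanifold $E''=E'$, which has half the dimension. At the critical point the density is $\varkappa$, and the mixed block of the Hessian is \eqref{Hess-eq}. By Lemma \ref{phase-lem}(ii), the resulting factor has absolute value $|\hbar^{d_\la}/\Delta|_{k'}$.
\end{proof}

\begin{lemma}\label{slice-lem}
Assume that $\varphi(x)$ is regular semisimple and that the modification is given by $\mu\in\La_x\cap\Wt(\la)$. Then near $(E',\varphi)$,
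$$T^b_{\la,x}=c\,|\hbar|_{k'}^{(d_\la-d_{\mu^+})/2}\,T^b_{\mu^+,x},$$
where $c\in\mathbb C$ is independent of $\hbar$ and locally constant in $x$.
\end{lemma}

\begin{proof}
Trivialize $E$ at $x$ so that the centralizer of $\varphi$ is constant. In this proof $G$ stands for the inner form $\Aut(E_x)$. Near $t^\mu$, the variety $\ov{\Gr}{}^\la$ is the product of $\Gr^{\mu^+}$ and the slice $\cW$ consisting of its points of the form $w=(1+w_1t^{-1}+\ldots)t^\mu$. Loop rotation contracts $\cW$ to the vertex $t^\mu$, and the smooth locus of $\cW$ has a symplectic form of weight one (see \cite[Sec.\ 2]{KWWY}). Hence our measure is locally a product, and its factor on $\cW$ is homogeneous of degree $(d_\la-d_{\mu^+})/2$.

\medskip
\noindent
{\bf Step 1}. We claim that $\ell_0(w)=\lan\varphi(x),w_1\ran$ has no critical points on the strata $\cW\cap\Gr^{\la'}$, other than the vertex. Let $\fL_w=\Ad(w)\fg[[t]]$. The polar part of any $Y\in\fL_w$ acts at $w$ in the same way as an element of $\fg[[t]]$, so it is tangent to the stratum. The derivative of $\ell_0$ along it is $\Res\lan\varphi(x),Y\ran dt$. If all these derivatives vanish, then $\varphi(x)\in\fL_w$ by self-duality. By Lemma \ref{Springer-lem}(iii), $w$ is then given by a cocharacter. So it is fixed by loop rotation, and is the vertex.

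\medskip
\noindent
{\bf Step 2}. It suffices to apply both operators to the waves $\psi((Q(u')+\lan\xi',u'\ran)/\hbar)$, where $Q$ is a fixed quadratic form centered at $E'$. For large $D$ the map $p'$ is an immersion on $\Gr^{\mu^+}$. So we can choose $Q$ to make the Hessian along $\Gr^{\mu^+}$ nondegenerate. Integrating in these directions by Lemma \ref{phase-lem}(ii), we find that the ratio of the two results is a constant times
$$\int_\cW\psi(\Phi(w)/\hbar)\,dw,$$
taken over a small neighborhood of the vertex. The function $\Phi$ vanishes at the vertex and depends analytically on the parameters $(E,\xi',x)$. At their initial values, its differential at the vertex is the residue pairing with $\varphi$. Hence the part $\ell$ of $\Phi$ of weight one is close to $\Tr\ell_0$.

Write $w=s\cdot w'$, with $s\in\varpi^{\mathbb Z}$ and $w'$ in a fixed compact shell. Then $\Phi(w)/s=\ell(w')+O(s)$. The tangent spaces to the strata are spanned by the vector fields coming from $\fg[[t]]$, projected to $\cW$, and their flows preserve the measure for small times. By Step 1 and Lemma \ref{phase-lem}(i), applied along these flows, the shells with $|s|>c'|\hbar|$ contribute zero, for some constant $c'$. On the remaining region $\psi(\Phi/\hbar)=\psi(\ell/\hbar)$. After rescaling by $\hbar$, we get the required power of $|\hbar|_{k'}$ times the integral of $\psi(\ell)$ over a fixed compact set. This integral is locally constant in the parameters.
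\end{proof}

\begin{prop}\label{model-prop}
Let $\Sigma$ be a compact family of good pairs, and let $B$ be small. For $(\la,x)\in\Sigma$,
$$\Theta^{-1}T_{\la,x}\Theta=|\hbar|_{k'}^{d_\la/2}\sum_{\mu\in\La_x\cap\Wt(\la)}c_{\la,x,\mu}\,R_{x,\mu},$$
where $c_{\la,x,\mu}(p)$ is a function on $P$, independent of $\hbar$ and locally constant in $(x,p)$. For $\mu\in W\la$ its values are $|\Delta_\mu(x)|_{k'}^{-1/2}$ times roots of unity. Each summand is the action of an operator $T_{\la,x}[\Xi]$.
\end{prop}

\begin{proof}
Work near one source point $m'\in\cM_B$, where $\Theta$ is given by a unitary $Q$ and a triple $(H_0,\Om,V)$. By Lemmas \ref{prop-lem} and \ref{Springer-lem}(iii), on $\cV(\Om)$ the operator $T_{\la,x}$ is a sum of operators $T^b_{\la,x}$, one for each $\mu$.

Let $\mu\in W\la$, and let $T'$ be the unitary operator of Lemma \ref{extremal-lem}. Here $\Delta=\pm\Delta_\mu(x)$, and $\tau$ covers the translation $m'\mapsto m=m'-\si_{x,\mu}$. By Lemma \ref{FIO-lem}(ii), the operator $T'QR_{x,\mu}^{-1}$ is elliptic on $\cL$, with $S=F(m')-(F(m')-F(m))=F(m)$. The triple $(H_0,\tau\Om,V-\si_{x,\mu})$ is adapted. So by Lemma \ref{lift-lem}, the map $\vol(H_0)^{-1/2}[T'QR_{x,\mu}^{-1}(\cdot)]$ is a unit multiple of $\Theta$ near $m$. Both maps are isometries, so this unit is a root of unity.

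The other weights reduce to this case by Lemma \ref{slice-lem}. All coefficients are locally constant in $(x,m)$, so after shrinking $B$ they do not depend on $a$. Finally, since $(\la,x)$ is good, the frequencies of the summands lie in disjoint balls $\Xi$.
\end{proof}

\section{The proofs of Theorems A and B}

\subsection{The eigenbasis}

Here we prove parts (ii) and (iii) of Theorem A.

\medskip
\noindent
{\bf Step 1}. Let $L'\subset L$ be an open subgroup under which all the functions $c_{\la,x,\mu}$ are invariant. Shrink $B$ so that each $\si_{x,\mu}(a)$ is constant modulo $L'$. Then conjugation by $R_{x,\mu}$ translates functions on $P/L'$ by $\si_{x,\mu}(a_0)$.

Let $\Gamma$ be the free abelian group on the pairs $(x,\mu)$ with $(\mu^+,x)\in\Sigma$. It acts on $P/L'$ by these translations, and its orbits are the cosets of $P^\natural$. The summands in Proposition \ref{model-prop} come from $\cH$, so they commute. Hence the functions $|\Delta_\mu(x)|_{k'}^{1/2}c_{\mu^+,x,\mu}$ extend to a $1$-cocycle of $\Gamma$, with values in maps from $P/L'$ to roots of unity.

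By Shapiro's lemma, on each orbit the class of this cocycle is a character of the stabilizer. The group of roots of unity is divisible, so this character extends to $\Gamma$. Thus, after we compose $\Theta$ with multiplication by a function on $P/L'$, independent of $\hbar$, the functions $c_{\mu^+,x,\mu}$ become constant on the cosets of $P^\natural$. The remaining summands commute with these ones, so all $c_{\la,x,\mu}$ are now constant on cosets. Hence the basis $\Psi_{\nu,a,\chi}=\Theta(e_{\nu,a,\chi})$ satisfies \eqref{main-eq}.

\medskip
\noindent
{\bf Step 2}. Suppose that $(a,\chi)$ and $(a',\chi')$ give the same eigenvalues for the same $\nu$. Applying the operators $T_{\la,x}[\Xi]$, we get $\chi(\si_{x,\mu}(a))=\chi'(\si_{x,\mu}(a'))$ whenever $(\mu^+,x)\in\Sigma$.

Take the product of these equalities over a tuple $y\in I$ from Lemma \ref{angle-lem}(iii), and let $p_0+L$ be the image of $I$. As in \eqref{mult-eq}, the left side becomes $\chi_0(p_0)\psi(S(y,a)/\hbar)$, where $S(y,a)=\sum_iS_{x_i,\mu_i}(a)-\lan a,\log p_0\ran$. Write
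$$S(y,a)-S(y,a')=\lan a-a',v(y,a,a')\ran$$
with $v$ analytic. By Lemma \ref{angle-lem}, $v(\cdot,a_0,a_0)$ is an isomorphism $I\to L$. For small $B$ the same holds for $v(\cdot,a,a')$. Hence $\psi(\lan a-a',\cdot\ran/\hbar)$ is constant on $L$, i.e., $\chi_0=\chi_0'$ on $L$. Passing to an equivalent pair, we can assume that $a'=a$. Then $\chi$ and $\chi'$ agree on $L$ and on the points $\si_{x,\mu}(a)$, which together generate $P^\natural$. \qed

\subsection{The direct summand}\label{summand-sec}

Let $\cH^\times$ be the set of elements of $\cH$ that preserve $\cS_\hbar(B)$ and act on it invertibly. Let $\cN\subset\cS$ be the set of vectors killed by some element of $\cH^\times$. This is an $\cH$-submodule with $\cN\cap\cS_\hbar(B)=0$. We will prove that
\begin{equation}\label{sum-eq}
\cS=\cS_\hbar(B)\oplus\cN .
\end{equation}

This implies Theorem A(i). Indeed, let $T\in\cH$. Since $T\cS_\hbar(B)$ is finite-dimensional, some $\Pi\in\cH^\times$ maps it into $\cS_\hbar(B)$. Hence $T\cS_\hbar(B)=T\Pi\cS_\hbar(B)\subset\cS_\hbar(B)$. Furthermore, an eigenvalue occurring in $\cS_\hbar(B)$ does not vanish on any element of $\cH^\times$, so it cannot occur in $\cN$.

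Fix $X$ and $U$ as in Lemma \ref{trunc-lem}. By Lemma \ref{class-lem}(ii), in arguments near one point of $Z$ we are free to enlarge $\cX$ and $D$. Step 1 is modeled on the proof in \cite{AGKRRV} that Hecke eigensheaves have nilpotent singular support.

\medskip
\noindent
{\bf Step 1}. Let $z=(E',\varphi)\in Z$, with $\Hit(z)\neq0$. We claim that there are a neighborhood $\Om$ of $z$ and $c>0$ such that $[\cV_{\hbar'}(\Om)]\subset\cN$ whenever $|\hbar'|\le c|\hbar|$.

On a finite cover of $C$ write $\varphi_\ft=\sum\mu_j\eta_j$, where $0\neq\mu_j\in\La$ and the forms $\eta_j$ are linearly independent over $\Q$. Set $\mu=\mu_1$ and $\la=\mu^+$. An element of $\La_\Q$ which is not orthogonal to $\mu$ is not orthogonal to $\varphi_\ft$. Hence the following forms are nonzero:
$$\lan\mu,\varphi_\ft\ran;\qquad\lan\mu-\mu',\varphi_\ft\ran\ \text{ for }\mu'\in\Wt(\la)\setminus\{\mu\};\qquad\alpha(\varphi_\ft)\ \text{ for }\alpha(\mu)\neq0 .$$
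Choose a point of the cover at which neither these forms nor any other nonzero $\alpha(\varphi_\ft)$ vanish. We can take it \'etale over its image $x\neq x_0$ and with the same residue field $k'$, because the points of $C(k')$ with a smaller residue field are nowhere dense.

Over $k'[[t]]$ the field $\varphi$ lies in a Levi subalgebra in which $\mu$ is central. So $\mu(t)$ gives a modification $(E,E')$ for which $\varphi$ stays regular. Lemma \ref{extremal-lem} applies to this modification and to its inverse. By Lemma \ref{Springer-lem}(ii), each of them is the only one with its source, type and frequency.

Let $\Xi$ be a small ball around $\lan\mu,\varphi_\ft(x)\ran$, not containing $0$. Form $T'=T_{\la,x}[\Xi]$ and $T''=T_{(-\mu)^+,x}[-\Xi]$, using $\hbar'$ in place of $\hbar$. By Lemma \ref{prop-lem} and the compactness of Schubert varieties, near the respective source points these operators coincide with the contributions of our two modifications. So $T''T'$ is elliptic on the diagonal with $S=0$, and acts on $\cV_{\hbar'}(\Om)$ by a scalar $s\neq0$.

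On the other hand, the restriction of $T_{\la,x}$ to $\cS_\hbar(B)$ is constant in $x$ at the scale $|\hbar|$. Since $0\notin\Xi$, the operator $T'$ kills $\cS_\hbar(B)$ when $|\hbar'|\le c|\hbar|$. Thus $1-s^{-1}T''T'$ lies in $\cH^\times$ and kills $[\cV_{\hbar'}(\Om)]$.

\medskip
\noindent
{\bf Step 2}. We claim that $\cS=[\cV_\hbar(\Om_2)]+\cN$ for a compact open $\Om_2$ independent of $\hbar$.

Let $\Om_1\subset T^*U$ be the bundle of unit balls. By Lemma \ref{trunc-lem}, $\cS$ is the union of the spaces $[\cV_{\hbar'}(\Om_1)]$. Each point $z$ of the compact set $\Om_1\setminus\varpi^2\Om_1$ has a neighborhood $\Om$ such that, for $|\hbar'|\le c|\hbar|$,
$$[\cV_{\hbar'}(\Om)]\subset[\cV_{\hbar'}(\varpi^2\Om_1)]+\cN .$$
Indeed, for $z\notin Z$ we use Lemma \ref{class-lem}(i). For nilpotent $z$ we use Lemmas \ref{trunc-lem}(iii) and \ref{class-lem}(ii). For the other points we use Step 1. Since $\cV_{\hbar'}(\varpi^2\Om_1)=\cV_{\hbar'/\varpi^2}(\Om_1)$, the claim follows by choosing a finite subcover and using induction on the valuation of $\hbar'$.

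\medskip
\noindent
{\bf Step 3}. Let $a\in\cA^\diamond$ and $a'\in\cA$ be distinct, with lifts $\varphi_\ft$ and $\varphi_\ft'$ on a common cover. Set $e(\mu)=\lan\mu,\varphi_\ft\ran$ and $e'(\mu)=\lan\mu,\varphi_\ft'\ran$. We claim that $e(\mu)\notin e'(\Wt(\mu^+))$ for some $\mu\in\La$.

Otherwise $e(\Wt(\la))\subset e'(\Wt(\la))$ for all $\la$. By \eqref{inj-eq}, $e$ is injective. So these two sets are equal and $e'$ is injective on $\Wt(\la)$. Removing the smaller sets of weights, we get $e(W\la)=e'(W\la)$. Thus $\La$ is the union of the kernels of $e-e'w$, $w\in W$. Then $e=e'w$ for some $w$, which gives $a=a'$.

\medskip
\noindent
{\bf Step 4}. It remains to show that each $z\in\Om_2$ has a neighborhood $\Om$ with $[\cV_\hbar(\Om)]\subset\cS_\hbar(B)+\cN$. By Proposition \ref{embed-prop}, we can assume that $z\in Z$ and $a'=\Hit(z)\notin B$.

For each $a\in B$ choose $\mu$ as in Step 3, and choose a general point $x$ as in Step 1. Let $\Xi$ be a small ball around $\lan\mu,\varphi_\ft(x)\ran$, and set $\Pi_a=T_{\mu^+,x}[\Xi]$. By Lemmas \ref{prop-lem} and \ref{Springer-lem}(i), $\Pi_a$ kills $\cV_\hbar(\Om)$ for a small neighborhood $\Om$ of $z$. By Proposition \ref{model-prop}, applied at $a$, it is invertible on $\cS_\hbar(B_a)$ for a small ball $B_a\ni a$.

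Finitely many $B_a$ cover $B$. The space $\cS_\hbar(B)$ is the sum of the corresponding $\cS_\hbar(B_a)$, and each of these is preserved by all the chosen operators. So a generic linear combination of these operators lies in $\cH^\times$, and it kills $[\cV_\hbar(\Om)]$. This proves \eqref{sum-eq} and finishes the proof of Theorem A. \qed

\subsection{The proof of Theorem B}

We have $\cS(U)_\hbar=\cV(U\times O^N)$. The Hitchin map is dominant on each component of the cotangent bundle, so the complement of $\Hit^{-1}(\cA^\diamond)$ in $U\times O^N$ has measure zero. Choose a compact open subset $\Om$ of relative volume at least $1-\delta$ with $\Hit(\Om)\subset\cA^\diamond$. Cover $\Hit(\Om)$ by finitely many balls $B_i$ as in Theorem A.

The preimage of $U$ in $X$ is isomorphic to $U\times H$. Up to a constant, the class of $f\in\cS(U)$ is $[f\otimes1_{H_0}]$, for a compact open subgroup $H_0$. By Proposition \ref{embed-prop}, $\cV(\Om)$ maps into $\sum_i\cS_\hbar(B_i)$. On such vectors the pairing \eqref{pairing-eq} is a positive multiple of the $L^2$-product on $U$, so the map is injective on $\cV(\Om)$. Finally, $\dim\cV(\Om)=|\hbar|^{-N}\vol(\Om)\ge(1-\delta)\dim\cS(U)_\hbar$. \qed

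\end{document}
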